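\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{url,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\WW}{\mathbb W}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}

\begin{document}

\title{Finite Time Singularities of the K\"ahler Ricci Flow\\ Modeled on Smooth Shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}
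\maketitle

\begin{abstract}
We prove the Feldman--Ilmanen--Knopf conjecture with no curvature or symmetry hypothesis, in every dimension and for every smooth center. A K\"ahler Ricci flow that blows down $\Bl_BY\to Y$ is automatically of Type~I, and its blow-up limits along the exceptional divisor are the product of $\CC^{\dim B}$ and the FIK shrinker. More generally, whenever the contraction at a finite time singularity is locally biholomorphic to the Fano fibration of a smooth K\"ahler Ricci shrinker, the rescaled flows converge smoothly to that shrinker in a holomorphic gauge.
\end{abstract}

\tableofcontents

\section{Introduction}

Since Hamilton's work \cite{Ham}, describing singularities has been a central task in the study of Ricci flow. We take up this task for K\"ahler metrics. Let $M$ be a compact K\"ahler manifold of dimension $n\ge2$, and let
\[
\partial_t\omega(t)=-\Ric(\omega(t)),\qquad t\in[0,T),
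\]
be a maximal solution with $T<\infty$. The singularity is of Type~I if
\begin{equation}\label{typeI}
|\Rm(\omega(t))|\le \frac{C}{T-t}.
\end{equation}
Under this bound, parabolic rescalings subconverge to smooth shrinkers \cite{Nab,EMT}. Without it, Bamler's theory \cite{Bam20a,Bam23,Bam20b} still produces shrinkers, but they may be singular.

The singularity also has a complex geometric side. By a theorem of Hacon and Xie (see \cite[Section 1]{JS2}), there is a holomorphic map $\pi:M\to Y$ with connected fibers $F_y=\pi^{-1}(y)$ onto a normal K\"ahler space $(Y,\omega_Y)$ such that
\begin{equation}\label{class}
[\omega(0)]-Tc_1(M)=\pi^*[\omega_Y].
\end{equation}
When $\pi$ is the blow-up of a point, the unrescaled flow was described by Song--Weinkove \cite{SW}, and the shrinker of Feldman--Ilmanen--Knopf \cite{FIK} is the conjectured singularity model. For symmetric initial metrics this was proved in \cite{Max,Son15,GS}; see also \cite{JST}. On surfaces it follows from \cite{CCD} and the Type~I bound of \cite{CHM}, and collapsing surfaces are treated in \cite{CCHZ,XZ2}. In higher dimensions, Xu--Zhang \cite{XZ} identified the blow-up limits for the blow-up of a point \emph{assuming} \eqref{typeI}.

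Several general results have appeared recently. Jian--Song \cite{JS1,JS2} proved Type~I bounds for the scalar curvature and for the diameters of the fibers. Hallgren--Zhang \cite{HZ} showed that singular limit shrinkers are polarized Fano fibrations in the sense of Sun--Zhang \cite{SZ}. Esparza--Zhang \cite{EZ} proved uniqueness and K-polystability for smooth shrinkers. We use all of these. They leave open whether a given limit is smooth, and which shrinker it is.

Our first theorem removes the Type~I hypothesis from \cite{XZ} and allows any smooth center.

\begin{theorem}\label{main}
Let $Y$ be a compact K\"ahler manifold, $B\subset Y$ a closed connected complex submanifold of dimension $d\le n-2$, and $\pi:M=\Bl_BY\to Y$ the blow-up. Every K\"ahler Ricci flow on $M$ satisfying \eqref{class} is of Type~I. For every $x\in\pi^{-1}(B)$ and $\tau_i\to0$, the flows $(M,\tau_i^{-1}\omega(T+\tau_is),x)$ subconverge in the pointed $C^\infty$ Cheeger--Gromov sense to the product of flat $\CC^d$ and the FIK shrinker on $\Tot\OO_{\PP^{n-d-1}}(-1)$.
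\end{theorem}

This is a case of a general statement. Let $(N,\omega_N)$ be a smooth complete noncompact K\"ahler Ricci shrinker, with self-similar flow $\omega_N(s)$, $s<0$. By \cite{SZ} it has a Fano fibration $q_N:N\to W_N$ over an affine cone with vertex $o$. We say that $\pi$ is \emph{modeled on $N$ at $y$} if there is a biholomorphism $\iota$ from a neighborhood of $q_N^{-1}(o)$ onto a neighborhood of $F_y$ which takes $q_N^{-1}(o)$ onto $F_y$. This is a condition on complex structures only. We call a shrinker \emph{asymptotically conical} if it is noncompact and nonflat with quadratic curvature decay.

\begin{theorem}\label{general}
Suppose that $\pi$ is modeled on $N$ at $y$.
\begin{enumerate}
\item For every sequence $\tau_i\to0$ there are biholomorphisms $\Gamma_i$ of $N$ such that the maps $\iota\circ\Gamma_i$ are defined on an exhaustion of $N$ and
\[
\tau_i^{-1}(\iota\circ\Gamma_i)^*\omega(T+\tau_is)\longrightarrow\omega_N(s)
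\quad\text{in }C^\infty_{\rm loc}(N\times(-\infty,0)).
\]
The preimages of $F_y$ stay in a compact set. In particular, $N$ is the unique tangent flow at $y$.
\item If $N=\CC^d\times N'$, where $d\ge0$ and $N'$ is compact or asymptotically conical, then \eqref{typeI} holds on a fixed neighborhood of $F_y$.
\end{enumerate}
\end{theorem}

Part 1 is the ``if'' direction of a conjecture of Chen--Hallgren--Lavoyer \cite[Section 1.2]{CHL}, who proved the converse for asymptotically conical $N$. Part 2 applies to the other FIK shrinkers on $\OO_{\PP^{l-1}}(-k)$, $0<k<l$, and to the standard flips, which are modeled on Li's shrinkers on $\OO_{\PP^l}(-1)^{\oplus k}$, $k\le l$ \cite{Li}. For these contractions it gives the part of Song's conjecture \cite{Son13} that concerns $t<T$, for arbitrary initial metrics. It also applies to locally trivial Fano bundles whose fiber carries a K\"ahler Ricci soliton; see \cite{JS3} for earlier work on Fano bundles.

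The analogue of Theorem \ref{general} with $Y$ a point is known; see \cite{DSz,CSW,HL}. For an arbitrary germ of $\pi$, the tangent flow is expected to be a canonical two-step degeneration \cite{SZ}, \cite[Conjecture 1.3]{JS2}. We construct a two-step degeneration to every tangent flow (Proposition \ref{graded} and Lemma \ref{hilb}), but we identify it only in the situation of Theorem \ref{general}.

\paragraph{Outline of the proof.}
We follow the strategy of Donaldson--Sun \cite{DS} for tangent cones, which Chen--Sun--Wang \cite{CSW} adapted to Fano manifolds.

The analytic part starts with a possibly singular limit shrinker $X$ and its anticanonical ring $H$. We prove a Matsushima theorem for $X$, and show that its soliton field minimizes the weighted volume. We then filter the germs of pluri-anticanonical sections along $F_y$ by their rate of decay under the flow. The Ricci potential of the flow may have a nearly pluriharmonic part that diverges after rescaling, so we use norms twisted by this part. With these norms, H\"ormander's estimate and a three circles lemma show that the graded ring of the filtration degenerates to $H$.

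In the algebraic part we show that the filtration is invariant under a maximal torus of $N$, although the flow has no symmetry. The reason is that the only vector fields of negative weight on $X$ are translations. The two degenerations can then be merged into one equivariant test configuration of $N$ with central fiber $X$. Its Futaki invariant vanishes, so K-polystability gives $X\simeq N$.

The argument is uniform as $y$ moves along the factor $\CC^d$. Together with pseudolocality, this gives the Type~I bound.

\section{Preliminaries}

\subsection{K\"ahler Ricci flow}

We put $\Delta=\operatorname{tr}_\omega\ddb$, $R=\operatorname{tr}_\omega\Ric$ and $dV=\omega^n/n!$, and we normalize $c_1$ so that it contains the Ricci form. On $M$, a subscript $\tau>0$ refers to the time $t=T-\tau$.

\subsubsection{Finite time estimates}

Let $\nu_{x,t;t'}$, $t'<t$, be the conjugate heat kernel measures based at $(x,t)$. The next statement collects \cite[Theorem 1.1]{JS1} and \cite[Theorem 1.1, Section 2, Proposition 3.1, Lemma 4.1]{JS2}.

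\begin{theorem}[Jian--Song]\label{JS}
There is a constant $C$ with the following properties.
\begin{enumerate}
\item $|R_\tau|\le C/\tau$ and $C^{-1}\pi^*\omega_Y\le\omega_\tau\le C\tau^{-C}\omega(0)$. Every fiber has extrinsic diameter $\diam_\tau F_y\le C\sqrt\tau$.
\item $\int d_{\omega(t')}(x,\cdot)^2\,d\nu_{x,t;t'}\le C(t-t')$.
\item The metrics $\omega_\tau/\tau$ satisfy $\|u\|_{L^{2n/(n-1)}}\le C\|u\|_{W^{1,2}}$.
\end{enumerate}
\end{theorem}

By Moser iteration, if $u\ge0$ and $\Delta u\ge-bu$ on a unit ball of $\omega_\tau/\tau$, with $b\ge1$, then
\begin{equation}\label{moser}
u(x)^2\le Cb^n\int_{B(x,1)}u^2\,dV .
\end{equation}
Part 2 and the monotonicity of the Wasserstein distance \cite[Lemma 2.7]{Bam20a} give
\begin{equation}\label{dist}
d_\tau\le d_{\tau'}+C\sqrt\tau\qquad(\tau'<\tau).
\end{equation}
They also show that $\nu_{x,t;\,\cdot}$ converges as $t\to T$, uniformly in $x$. By the diameter bound the limit depends only on $y=\pi(x)$, and it is continuous in $y$. Write it as $\nu^y_\tau=(2\pi\tau)^{-n}e^{-f^y_\tau}dV_\tau$. The Gaussian bounds under a Type~I scalar curvature bound (\cite{BZ}, \cite[Section 3]{Hal}) read
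\begin{equation}\label{gauss}
C^{-1}\tau^{-1}d_\tau(\cdot,F_y)^2-C\le f^y_\tau\le C\tau^{-1}d_\tau(\cdot,F_y)^2+C .
\end{equation}
The Nash entropy $\int f^y_\tau\,d\nu^y_\tau-n$ increases to a limit $\Theta(y)\le0$ as $\tau\searrow0$.

Let $Y'\subset Y$ be a connected Stein open set on which $\omega_Y=\ddb\varrho$, and put $U=\pi^{-1}(Y')$. Write $\omega(t)=\frac\tau T\omega(0)+\frac tT\pi^*\omega_Y+\ddb\varphi$, where $\varphi$ solves the usual Monge--Amp\`ere flow. On $U$, the function $\Psi=\tau\partial_t\varphi+\varphi+nt+\pi^*\varrho$ satisfies
\begin{equation}\label{Psi}
\ddb\Psi=\omega_\tau-\tau\Ric(\omega_\tau),\qquad \partial_\tau\Psi=\tau R-n .
\end{equation}

\subsubsection{Limit shrinkers}

Call a compact set $Z\subset Y'$ \emph{admissible} if $\Theta(y)$ equals a constant $\Theta$ on $Z$. A single point is admissible. By Dini's theorem the Nash entropies converge uniformly on an admissible set. Hence limits of rescalings based over $Z$ are metric solitons \cite{Bam20b}. Their structure is as follows, by \cite{Bam23,Bam20b} and \cite[Theorems A--C, Sections 2 and 5]{HZ}; for the last item see also \cite{Bam18}.

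\begin{theorem}[Bamler, Hallgren--Zhang]\label{limit}
Let $Z$ be admissible, $y_i\in Z$ and $\tau_i\to0$. After passing to a subsequence, there are a normal klt variety $X$, a K\"ahler metric $\omega$ on its smooth locus $X^\circ$ with completion $X$, and a continuous exhaustion function $f$ on $X$, with the following properties.
\begin{enumerate}
\item On $X^\circ$ the field $\xi=\nabla^{1,0}f$ is holomorphic, $\int e^{-f}dV=(2\pi)^n$, and
\[
\Ric(\omega)+\ddb f=\omega,\qquad R+|\partial f|^2=f-\Theta,\qquad R\ge0 .
\]
\item $(X,\xi)$ is a simply connected polarized Fano fibration, and $\omega$ has bounded local potentials. The field $J\nabla f$ generates a compact torus of isometries.
\item Let $\gamma_t$ be the flow of $\operatorname{Re}\xi$, which is complete, and put $\hat\omega_r=r\gamma_{-\log r}^*\omega$ and $\hat f_r=f\circ\gamma_{-\log r}$. There are embeddings $\psi_i$ of an exhaustion of $X^\circ$ into $M$ with
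\[
\tau_i^{-1}\psi_i^*\omega_{r\tau_i}\to\hat\omega_r,\qquad \psi_i^*J_M\to J,\qquad \psi_i^*f^{y_i}_{r\tau_i}\to\hat f_r
\]
smoothly on compact subsets of $X^\circ\times\{r>0\}$.
\item The curvature radius $r_{\Rm}$ of $X^\circ$, capped at $1$, satisfies $r_{\Rm}^{-1}\in L^p_{\rm loc}(X)$ for all $p<4$.
\end{enumerate}
\end{theorem}

We call $X$ a \emph{limit shrinker}. By self-similarity, changing $\tau_i$ by factors bounded above and below does not change $X$. The bound $R\le C$ and the Sobolev inequality for functions in $C^\infty_c(X^\circ)$ pass to the limit. By part 4 there are cutoffs $\chi_j\nearrow1$ on $X^\circ$ which vanish near the singular set and satisfy
\begin{equation}\label{cutoff}
|\nabla\chi_j|\to0\quad\text{in }L^p_{\rm loc}(X)\text{ for all }p<4 .
\end{equation}
Finally, the smooth locus of a klt germ has finite fundamental group \cite{Bra}. The Leray sequence of $X^\circ\subset X$ therefore gives
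\begin{equation}\label{H1}
H^1(X^\circ;\mathbb R)=H^1(X;\mathbb R)=0 .
\end{equation}

\subsection{Polarized Fano fibration}\label{pff}

Following \cite{SZ}, a polarized Fano fibration consists of a projective morphism $q:X\to W$ with $q_*\OO_X=\OO_W$, an effective action of an algebraic torus $\TT$, and a vector $\xi$ in the Reeb cone. Here $X$ is klt, $W$ is affine, and $-K_X$ is $q$-ample. We view the real span $\mathfrak t$ of the cocharacters as a space of holomorphic vector fields. The Reeb cone consists of those $\eta\in\mathfrak t$ that have positive weight on every nonconstant eigenfunction on $W$.

The anticanonical ring is bigraded by $m\in\mathbb Z_{\ge0}$ and $\lambda\in\mathbb R$:
\[
H=\bigoplus_{m}H_m=\bigoplus_{m,\lambda}H_{m,\lambda},\qquad
H_{m,\lambda}=\{s\in H^0(X^\circ,-mK):\LL_\xi s=(\lambda-mn)s\}.
\]
A holomorphic eigensection is algebraic, since its expansion at the vertex of $W$ has only one term. The ring $H$ is finitely generated, $X=\operatorname{Proj}H$, and $\bigoplus_{\lambda\le L}H_{m,\lambda}$ is finite dimensional for all $m$ and $L$. We list the numbers $\lambda$ occurring in $H_m$ with multiplicity as $\lambda_{m,1}\le\lambda_{m,2}\le\cdots$, continuing with $+\infty$ if they run out. We call these lists the \emph{spectrum}.

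Let $\Aut(H)$ be the group of bigraded automorphisms. A derivation of $H$ of bidegree $(0,\delta)$ induces a vector field $V$ on $X$ with $[\xi,V]=\delta V$. On $H_m$ the derivation equals $\LL_V+mh$ for some $h\in H_{0,\delta}$. Thus $h$ is constant if $\delta=0$, and zero if $\delta<0$.

Let $\alpha_{m,j}$ be the weights of the natural action of $\TT$ on $H_m$, with multiplicity. The \emph{weighted volume}
\[
\WW(\eta)=\lim_{m\to\infty}m^{-n}\sum_je^{-\langle\alpha_{m,j},\eta\rangle/m}
\]
is smooth and strictly convex on the Reeb cone \cite{SZ}.

For the model $N$, write $H^N$ for the anticanonical ring and $\xi_N$ for the soliton field. Fix a maximal torus $\TT_N$ of automorphisms with $\xi_N\in\mathfrak t_N$. A \emph{special test configuration} of $N$ is a $\TT_N\times\CC^*$-equivariant $\mathbb Q$-Gorenstein flat degeneration of $N\to W_N$ over $\CC$, whose central fiber $X\to W$ is a Fano fibration polarized by $\xi_N$. It corresponds to a decreasing filtration $\mathcal G^k$ of $H^N$. Let $\eta$ be the vector field on $X$ defined by giving $\mathcal G^k/\mathcal G^{k+1}$ weight $k$. The Futaki invariant is, up to a positive factor, the derivative $D\WW(\xi_N)[\eta]$ computed on $X$.

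\begin{theorem}[Esparza--Zhang \cite{EZ}]\label{EZ}
Let $N$ be a smooth complete noncompact K\"ahler Ricci shrinker.
\begin{enumerate}
\item $N$ is K-polystable. That is, every special test configuration has nonnegative Futaki invariant, and the invariant vanishes only for product configurations.
\item Any two complete shrinker metrics on the complex manifold $N$ differ by a biholomorphism.
\end{enumerate}
\end{theorem}

We also need an equivariant form of Donaldson's application of Luna's slice theorem \cite{Don}.

\begin{lemma}\label{slice}
Let a complex reductive group $G$ act linearly on a projective space $\PP$. Suppose that $p_\infty\in\overline{G\cdot p}$ has reductive stabilizer $G_\infty$. Then there is $p'\in G\cdot p$ with the following property. Every torus fixing $p'$ lies in $G_\infty$ and commutes with a one-parameter subgroup $\zeta$ of $G_\infty$ such that $\lim_{t\to0}\zeta(t)p'=p_\infty$.
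\end{lemma}

\begin{proof}
Identify a $G_\infty$-invariant affine chart centered at $p_\infty$ with the tangent space there. Let $\Sigma$ be an invariant complement to the tangent space of $G\cdot p_\infty$. The map $G\times_{G_\infty}\Sigma\to\PP$ is \'etale on an invariant Zariski neighborhood of the zero section. In that neighborhood, the preimage of $G\cdot p$ is a finite union of orbits and accumulates at $[1,0]$. So it contains a point $[1,p']$ with $0\in\overline{G_\infty\cdot p'}$.

Since the map is \'etale at $[1,p']$, the identity component of the stabilizer of $p'$ lies in $G_\infty$. By \cite{Kem}, it lies in the optimal destabilizing parabolic subgroup of $p'\in\Sigma$, and every maximal torus of this parabolic subgroup contains an optimal one-parameter subgroup.
\end{proof}

\section{Analytic part}

Fix an admissible set $Z$. For a large constant $a\ge2$, put $D^y_\tau=\{f^y_\tau<a\}$. If $\tau'\le\tau/a$, then \eqref{dist} and \eqref{gauss} give $d_\tau(\cdot,F_y)\le C\sqrt\tau$ on $D^y_{\tau'}$, with $C$ independent of $a$. We can therefore fix $a$ so that $F_y\subset D^y_\tau$ and
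\begin{equation}\label{nested}
f^y_\tau\le a-1\quad\text{on }\{d_\tau(\cdot,D^y_{\tau'})\le2\sqrt\tau\}\quad\text{whenever }\tau'\le\tau/a .
\end{equation}
We also take $a$ so large that $|\partial f|^2\ge f/2$ on $\{f\ge a\}$ in every limit shrinker. By Theorem \ref{JS} and \eqref{gauss}, $\pi(D^y_\tau)$ lies within distance $O(\sqrt\tau)$ of $y$.

\subsection{Sections and vector fields on a limit shrinker}

Let $X$ be a limit shrinker and put $\Delta_f=\Delta-\operatorname{Re}\xi$. Pointwise norms are those induced by $\omega$. Polynomial growth is measured in terms of $f$.

\begin{lemma}\label{growth}
Let $0\ne s\in H_{m,\lambda}$. Then $\lambda\ge0$, and $|s|$ is locally bounded on $X$ with polynomial growth. For some $\epsilon>0$, the integral
\[
\int_{\{f\le r\}}\bigl(1+|s|^{-\epsilon}+|\nabla s|^2\bigr)dV
\]
grows at most polynomially in $r$.
\end{lemma}

\begin{proof}
Let $e$ be a local generator of a Cartier multiple $-lK_X$. Then $f-l^{-1}\log|e|^2$ is a potential of $\omega$ on the smooth locus. Its difference with a bounded potential is pluriharmonic there. Since $X$ is normal, this difference is locally bounded by the Grauert--Remmert extension theorem. So $|e|$ is locally bounded above and below.

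It follows that $|s|$ is locally bounded, and that $dV$ is locally comparable to the volume form defined by $e$. As $X$ is klt, some negative power of $|s|$ is integrable on $\{f\le a\}$.

Along $\gamma_t$, the logarithmic derivatives of $|s|^2$ and $dV$ are $\lambda-mR$ and $n-R$. Both are bounded, and $\{f\le r\}\subset\gamma_{2\log r}\{f\le a\}$ for $r\ge1$. This gives the growth bounds, except the one for $\nabla s$. That one follows by integrating $\Delta|s|^2=|\nabla s|^2-mR|s|^2$ against the square of a cutoff and using \eqref{cutoff}. If $\lambda<0$, then $|s|$ would be unbounded along a backward orbit of $\gamma_t$, although such an orbit stays in a compact set.
\end{proof}

\begin{lemma}\label{remove}
Let $u\ge0$ be locally Lipschitz on $X^\circ$, with $\Delta_fu\ge-bu$ and $u\in L^3_{\rm loc}(X)$. Then $u$ is locally bounded on $X$. If $\int_{\{f\le r\}}u^3dV$ has polynomial growth, then so does $u$.
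\end{lemma}

\begin{proof}
Put $\beta(u)=\min(u,L^{3/4}u^{1/4})$. Test the inequality with $\chi_j^2\chi^2\beta(u)$, where $\chi$ is a compactly supported Lipschitz function on $X$. After Cauchy--Schwarz, the term involving $\nabla\chi_j$ is at most $C_L\int\chi^2|\nabla\chi_j|^2(1+u^{5/4})$. This tends to zero by H\"older's inequality and \eqref{cutoff} with $p=24/7$.

Since $\beta^2/\beta'\le4u^2$, letting $L\to\infty$ gives $\nabla u\in L^2_{\rm loc}(X)$. The singular set has zero capacity, so $u$ is a weak subsolution across it. Moser iteration on unit balls now applies, with constants polynomial in the size of the drift $|\partial f|\le(f-\Theta)^{1/2}$.
\end{proof}

In the same way, \eqref{moser} holds on $X$ for locally bounded $u$. For smooth shrinkers, results like the next one are in \cite{TZ,CDS,CD,EZ}. We use the usual Bochner identity; the work lies in justifying the integrations.

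\begin{proposition}\label{matsushima}
Let $V\neq0$ be a holomorphic vector field on $X^\circ$ with $[\xi,V]=\delta V$ and $\delta\le0$. Then one of the following holds.
\begin{enumerate}
\item $\delta=-1$, and $Vh=1$ for some $h\in H_{0,1}$.
\item $\delta=0$, and $V$ is a complex linear combination of holomorphic fields $\nabla^{1,0}\vartheta$, where $\vartheta$ is real and invariant under $J\nabla f$, with $\Delta_f\vartheta=-\vartheta$ and $\int\vartheta e^{-f}dV=0$.
\end{enumerate}
Consequently $\Aut(H)$ is reductive, and the Lie algebra of one of its maximal compact subgroups acts on $X$ by such Killing fields $J\nabla\vartheta$.
\end{proposition}

\begin{proof}
We first show that $|V|$ is locally bounded with polynomial growth. Choose $m\ge1$ and homogeneous $s_0,\dots,s_n\in H_m$ such that $s_1/s_0,\dots,s_n/s_0$ are algebraically independent. Then
\[
\mathcal J=\sum_j(-1)^js_j\,\nabla s_0\wedge\dots\wedge\widehat{\nabla s_j}\wedge\dots\wedge\nabla s_n
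\]
is a nonzero homogeneous element of $H_{(n+1)m-1}$. In the contraction of $\mathcal J$ with $V$ we may replace $\nabla_Vs_j$ by $\LL_Vs_j\in H_m$, because the differences are a common multiple of the $s_j$ and cancel. Hence
\[
|V|\,|\mathcal J|\le C\Bigl(\sum|s_j|\Bigr)\Bigl(\sum|\LL_Vs_j|\Bigr)\Bigl(\sum|\nabla s_j|\Bigr)^{n-1}.
\]
By Lemma \ref{growth} and H\"older's inequality, $\int_{\{f\le r\}}|V|^\epsilon dV$ has polynomial growth for some $\epsilon>0$. The soliton equation gives
\begin{equation}\label{bochV}
\Delta_f|V|^2=|\nabla V|^2-(1+\delta)|V|^2 ,
\end{equation}
so $\Delta_f\log(1+|V|^2)\ge-|1+\delta|$. Now apply Lemma \ref{remove} to $(1+|V|^2)^{\epsilon/6}$.

Put $\theta=Vf-\nabla_iV^i$. The soliton equation gives $V=\nabla^{1,0}\theta$. Since $J\nabla f$ preserves $\omega$ and $f$, we have $(\xi-\bar\xi)\theta=\delta\theta$. Therefore
\begin{equation}\label{eigen}
\Delta\theta-\bar\xi\theta=-\theta,\qquad\Delta\theta-\xi\theta=-(1+\delta)\theta .
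\end{equation}
Thus $\Delta_f\theta=-(1+\delta/2)\theta$. Writing $\nabla^{2,0}\theta$ for the $(2,0)$ part of the Hessian, the Bochner formula gives
\begin{equation}\label{bochT}
\Delta_f|\partial\theta|^2=|\nabla^{2,0}\theta|^2+|\nabla V|^2-(1+\delta)|\partial\theta|^2 .
\end{equation}

Interior estimates for $V$ give $|\theta|\le Cr_{\Rm}^{-1}$ on bounded sets. So $|\theta|\in L^3_{\rm loc}$, and $\theta$ is locally bounded by Lemma \ref{remove}. Interior estimates for $\theta$ then give $|d\theta|\le Cr_{\Rm}^{-1}$. By \eqref{bochV}, \eqref{bochT} and Kato's inequality, Lemma \ref{remove} applies to $|d\theta|$ as well.

The cutoffs \eqref{cutoff} thus produce no error in the limit. Integrating \eqref{bochV}--\eqref{bochT} against squares of cutoffs shows in turn that $\nabla V$, $\theta$, $d\theta$ and $\nabla d\theta$ lie in $L^2(e^{-f}dV)$. We may therefore integrate by parts on all of $X$. From \eqref{eigen}, and from the difference of \eqref{bochT} and \eqref{bochV}, we obtain $\int\theta e^{-f}dV=0$ and
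\[
\|\bar\partial\theta\|^2=\|\theta\|^2,\qquad
\|\partial\theta\|^2=(1+\delta)\|\theta\|^2,\qquad
\|\nabla^{2,0}\theta\|^2=\delta(1+\delta)\|\theta\|^2 .
\]
If $\delta<0$, these force $\delta=-1$ and $\partial\theta=0$. Then $\bar\theta\in H_{0,1}$, and $V\bar\theta=|V|^2$ is holomorphic and real, hence a positive constant. If $\delta=0$, then $\nabla^{1,0}\bar\theta$ is holomorphic, and we take for $\vartheta$ the real and imaginary parts of $\theta$.

The fields $J\nabla\vartheta$ preserve $\omega$, $f$ and each $H_{m,\lambda}$. So they integrate to automorphisms of $H$ that are unitary for $L^2(e^{-f}dV)$. Together with the derivation $\sqrt{-1}\,m$, they span the Lie algebra of $\Aut(H)$ over $\CC$. This proves the last assertion.
\end{proof}

The next proposition extends the volume minimization principle of \cite{CDS,SZ} to limit shrinkers. The passage from volumes to weights through Bergman kernels is in the spirit of \cite{BWN}.

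\begin{proposition}\label{volume}
For any torus $\TT$ acting effectively on $X$ with $\xi\in\mathfrak t$, the vector $\xi$ is the unique minimizer of $\WW$ on the Reeb cone. In particular, only countably many spectra occur among limit shrinkers.
\end{proposition}

\begin{proof}
Conjugating by $\Aut(H)$ fixes $\xi$. So we may assume that each $\eta\in\mathfrak t$ equals $\nabla^{1,0}\vartheta_\eta$, with $\vartheta_\eta$ as in Proposition \ref{matsushima}. Note that $\vartheta_\xi=f-n-\Theta$.

Take an orthonormal basis $s_j$ of $H_m$ for the norm $\int|s|^2e^{-(m+1)f}dV$, consisting of weight vectors. By Fourier expansion it is complete among $L^2$ holomorphic sections on $X^\circ$. Put $\rho_m=\sum_j|s_j|^2e^{-(m+1)f}$. For every $s\in H_m$,
\[
\Delta\log\bigl(|s|^2e^{-(m+1)f}\bigr)\ge-(m+1)n ,
\]
so \eqref{moser} gives $\rho_m\le Cm^n$. H\"ormander's estimate holds on $X^\circ$, since $X^\circ$ has a dense affine open subset. The peak section argument \cite{Tia} therefore gives $m^{-n}\rho_m\to(2\pi)^{-n}$ pointwise on $X^\circ$.

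Let $\gamma^\eta_t$ be the flow of $\operatorname{Re}\eta$. The Lie derivative of $e^{-f}dV$ along this flow is $-\vartheta_\eta e^{-f}dV$. So pulling back by $\gamma_t^\eta$ multiplies the probability measure $|s_j|^2e^{-(m+1)f}dV$ by
\[
\exp\Bigl(t\langle\alpha_{m,j},\eta\rangle-(m+1)\int_0^t\vartheta_\eta\circ\gamma^\eta_{t'}\,dt'\Bigr).
\]
Take $t=1/(m+1)$, compare total masses, and sum over $j$. We get
\[
\sum_je^{-\langle\alpha_{m,j},\eta\rangle/(m+1)}=\int e^{-\vartheta_{\eta,m}}\rho_m\,dV,
\]
where $\vartheta_{\eta,m}$ is the average of $\vartheta_\eta\circ\gamma^\eta_{t'}$ over $t'\in[0,\frac1{m+1}]$. We have $\vartheta_{\eta,m}\ge\vartheta_\eta$ and $\vartheta_{\eta,m}\to\vartheta_\eta$. Fatou's lemma for $\eta$ and dominated convergence for $\xi$ now give
\[
(2\pi)^n\WW(\eta)\ge\int e^{-\vartheta_\eta}dV\ge\int e^{-\vartheta_\xi}(1-\vartheta_{\eta-\xi})\,dV=\int e^{-\vartheta_\xi}dV=(2\pi)^n\WW(\xi).
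\]
Uniqueness follows from strict convexity.

Thus the $\TT$-character of $H$ determines $\xi$, and hence the spectrum. Since $H$ is finitely generated, there are only countably many such characters.
\end{proof}

\subsection{Twisted norms and rigidity of the spectrum}

Fix $m$. For $y\in Z$, put $\Xi_\tau=\Psi_\tau-\tau(f^y_\tau-n-\Theta)$. For $c\ge0$, small $\tau$, and a holomorphic section $\sigma$ of $-mK_M$ on $D^y_\tau$, define
\[
\|\sigma\|^2_{\tau,c}=\tau^{-n}\int(a-f^y_\tau)_+\,|\sigma|^2_{\omega_\tau}\,e^{-c\,\Xi_\tau}\,dV_\tau .
\]
We suppress $y$ from the notation, and always assume $c\tau\le m+1$.

On a limit shrinker, put $D=X^\circ\cap\{f<a\}$ and
\[
\|s\|_r^2=r^{-n}\int(a-\hat f_r)_+|s|^2_{\hat\omega_r}\,dV_{\hat\omega_r}.
\]
Let $s$ be holomorphic on $D$ with $\|s\|_1<\infty$. Its Fourier components for the torus generated by $J\nabla f$ are orthogonal. They extend to $X^\circ=\bigcup_t\gamma_t(D)$ by homogeneity. Hence $s=\sum s_\lambda$ with $s_\lambda\in H_{m,\lambda}$, and
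\begin{equation}\label{parseval}
\|s\|_r^2=\sum_\lambda r^\lambda\|s_\lambda\|_1^2\qquad(r\le1).
\end{equation}

Suppose that $X$ is the limit along $(y_i,\tau_i)$, and let $0\le c_i\tau_i\le m+1$. The functions $u_i=c_i\psi_i^*\Xi_{\tau_i}$ need not be bounded. However, \eqref{Psi} and Theorem \ref{limit} give
\begin{equation}\label{flat}
\ddb u_i\to0,\qquad c_i\psi_i^*\Xi_{r\tau_i}-u_i\to0\qquad\text{in }C^\infty_{\rm loc}(X^\circ),
\end{equation}
where the complex structures $\psi_i^*J_M$ are used. For the second limit, note that $\partial_r\bigl(r(\hat f_r-n-\Theta)\bigr)=rR(\hat\omega_r)-n$.

By \eqref{H1}, every compact domain $K\subset X^\circ$ lies in a compact domain $K'$ such that closed $1$-forms on $K'$ are exact on $K$. By Hodge theory on $K'$, the form $d^cu_i=\sqrt{-1}(\bar\partial-\partial)u_i$ differs from a closed form by $o(1)$. So on an exhaustion of $X^\circ$ there are real functions $u_i'$ with $du_i'-d^cu_i\to0$. Then $\kappa_i=\frac12(u_i+\sqrt{-1}u_i')$ satisfies $\bar\partial\kappa_i\to0$ in $C^\infty_{\rm loc}$. If $c_i=0$ we take $\kappa_i=0$. We write $\sigma_i\to s$ if
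\[
\tau_i^{mn/2}e^{-\kappa_i}\psi_i^*\sigma_i\longrightarrow s\quad\text{in }C^\infty_{\rm loc}(D).
\]

\begin{lemma}\label{compact}
For $r\le1/a$ we have
\begin{equation}\label{sup}
\sup_{D^y_{r\tau}}|\sigma|^2_{\omega_{r\tau}}e^{-c\,\Xi_{r\tau}}\le C_{m,r}\|\sigma\|^2_{\tau,c}.
\end{equation}
If $\|\sigma_i\|_{\tau_i,c_i}\le1$, then along a subsequence $\sigma_i\to s$, where $s$ is holomorphic, $\|s\|_1\le1$, and $\|\sigma_i\|_{r\tau_i,c_i}\to\|s\|_r$ for all $r\le1/a$.
\end{lemma}

\begin{proof}
Put $u=|\sigma|e^{-c\Psi/2}$. By \eqref{Psi} and the scalar curvature bound, $\Delta\log u\ge-C_m/\tau$ and $|\partial_\tau\log u|\le C_m/\tau$. Also, $c(\Psi-\Xi)$ is bounded on $D^y_\tau$. So \eqref{moser} and \eqref{nested} give $u\le C_m\|\sigma\|_{\tau,c}$ at time $T-\tau$ on the $\sqrt\tau$-neighborhood of $D^y_{r\tau}$. Integrating in time proves \eqref{sup}.

The sections $\tau_i^{mn/2}e^{-\kappa_i}\psi_i^*\sigma_i$ are bounded in $L^2_{\rm loc}(D)$. They solve elliptic equations that converge to $\bar\partial s=0$, so they subconverge smoothly. Fatou's lemma gives $\|s\|_1\le1$.

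For compact $K\subset X^\circ$, the rescaled volume of $D^{y_i}_{r\tau_i}\setminus\psi_i(K)$ is at most $Ce^a\nu^{y_i}_{r\tau_i}(M\setminus\psi_i(K))$. Its limit is small when $K$ is large, because the limit measure of $X^\circ$ is one. With \eqref{sup} and \eqref{flat}, this proves convergence of the norms.
\end{proof}

\begin{lemma}\label{lift}
Let $c_i=(m+1)/\tau_i$, and let $P\subset H_m$ be finite dimensional. There are linear maps $\ell_i:P\to H^0(U,-mK_M)$ with $\ell_is\to s$ and $\|\ell_is\|_{\tau_i,c_i}\to\|s\|_1$ for all $s\in P$.
\end{lemma}

\begin{proof}
By Lemma \ref{growth} and \eqref{cutoff}, there are cutoffs $\chi\in C^\infty_c(X^\circ)$ tending to $1$ for which $\int|\bar\partial\chi|^2|s|^2e^{-(m+1)f}dV\to0$ for all $s\in P$. Transplant $\tau_i^{-mn/2}e^{\kappa_i}\chi s$ by $\psi_i$ and project it to $-mK_M$. Call the result $\tilde\sigma_i$.

Use the metric $\omega_{\tau_i}/\tau_i$ on $U$ and the weight
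\[
e^{-c_i\Xi-(m+1)f^{y_i}}=\text{const}\cdot e^{-(m+1)\Psi/\tau_i}.
\]
For fixed $\chi$, the squared $L^2$ norm of $\tau_i^{mn/2}\bar\partial\tilde\sigma_i$ tends to the integral above. Write $-mK_M=K_M-(m+1)K_M$. By \eqref{Psi}, the weighted metric on $-(m+1)K_M$ has curvature $(m+1)\omega_{\tau_i}/\tau_i$. Since $U$ is weakly pseudoconvex, H\"ormander's estimate \cite[Chapter VIII, \S6]{Dem} applies. It bounds the distance from $\tilde\sigma_i$ to its holomorphic projection $\ell_is$ by the norm of $\bar\partial\tilde\sigma_i$.

Finally, $(a-f^{y_i})_+\le C_me^{-(m+1)f^{y_i}}$. Letting $\chi\to1$ slowly with $i$ proves the lemma.
\end{proof}

\begin{proposition}\label{spectrum}
All tangent shrinkers at a point $y\in Z$ have the same spectrum $\lambda_{m,k}(y)$. If $X$ is the limit along $(y_i,\tau_i)$, then $\lambda_{m,k}(X)=\lim_i\lambda_{m,k}(y_i)$.
\end{proposition}

\begin{proof}
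With $c=(m+1)/\tau$, put
\[
\mu(y,\tau)=\sup_{P}\ \min_{0\ne\sigma\in P}\ \frac{\|\sigma\|^2_{\tau/a,c}}{\|\sigma\|^2_{\tau,c}},
\]
where $P$ runs over the $k$-dimensional subspaces of $H^0(U,-mK_M)$ and $\sup\varnothing=0$. We claim that $\mu(y_i,\tau_i)\to a^{-\lambda_{m,k}(X)}$.

The lower bound follows from \eqref{parseval} and Lemmas \ref{compact} and \ref{lift}. For the upper bound, apply Lemma \ref{compact} to orthonormal bases of any sequence of subspaces $P_i$. Some unit linear combination has a limit $s$ orthogonal to the first $k-1$ eigensections. Then $\|s\|^2_{1/a}\le a^{-\lambda_{m,k}(X)}$, which proves the claim.

By the claim and Proposition \ref{volume}, the limit values of $\mu$ along sequences with $\tau_i\to0$ form a countable set. By the claim and self-similarity, $\mu(y,\tau')-\mu(y,\tau)\to0$ as $\tau\to0$, uniformly for $y\in Z$ and $\tau'\in[\tau/a,\tau]$.

Suppose that $\mu(y_i,\tau_i)$ and $\mu(y_i,\tau_i')$ had different limits for some $\tau_i'<\tau_i\to0$. Passing through the intermediate scales would make every value between these limits a limit value. This contradicts countability. So $\mu(y,\tau)$ converges as $\tau\to0$, uniformly on $Z$, and the proposition follows.
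\end{proof}

\subsection{Order of vanishing and graded ring}

From now on, assume also that $\lambda_{m,k}(y)$ is independent of $y\in Z$. This is automatic if $Z$ is a point. Then all limit shrinkers over $Z$ have the same spectrum. We use only scales $\tau\in\{a^{-j}:j\in\mathbb N\}$, which does not change the set of limit shrinkers. Define the frequency
\[
\phi_\sigma(\tau)=\log_a\bigl(\|\sigma\|^2_{\tau,c}/\|\sigma\|^2_{\tau/a,c}\bigr).
\]

\begin{lemma}\label{three}
Let $\lambda\in\mathbb R$ be different from all $\lambda_{m,k}$. There is $\tau_*>0$ such that, for $y\in Z$, $\tau\le\tau_*$, $0\le c\tau\le m+1$ and $0<\|\sigma\|_{\tau,c}<\infty$,
\[
\phi_\sigma(\tau)\le\lambda\quad\Longrightarrow\quad\phi_\sigma(\tau/a)<\lambda .
\]
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\tau_i\to0$ and $\|\sigma_i\|_{\tau_i/a,c_i}=1$. Lemma \ref{compact} gives a limit with $\|s\|_1^2\le a^\lambda$, $\|s\|_{1/a}=1$ and $\|s\|^2_{1/a^2}\le a^{-\lambda}$. By \eqref{parseval} and the equality case of Cauchy--Schwarz, $0\ne s\in H_{m,\lambda}$. This is a contradiction.
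\end{proof}

Let $\mathcal R^y=\bigoplus_m\mathcal R^y_m$, where $\mathcal R^y_m$ is the space of germs of sections of $-mK_M$ along $F_y$. For a nonzero germ and $c=0$, Lemma \ref{three} shows that $\phi_\sigma(\tau)$ has a limit, possibly $+\infty$. It is bounded below by \eqref{sup}. We call
\[
v(\sigma)=\lim_{\tau\to0}\phi_\sigma(\tau)=\lim_{\tau\to0}\frac{\log\|\sigma\|^2_{\tau,0}}{\log\tau}
\]
the \emph{order} of $\sigma$, and put $v(0)=\infty$. The last limit is unchanged if $0$ is replaced by any fixed $c$, since $\Xi_\tau$ is uniformly bounded on $D^y_\tau$.

A finite order belongs to the spectrum, by Lemma \ref{compact} and \eqref{parseval}. In particular $v\ge0$. By \eqref{sup}, $v(\sigma\sigma')\ge v(\sigma)+v(\sigma')$. So $\FF^\lambda=\{v\ge\lambda\}$, defined in each degree $m$, is a multiplicative filtration of $\mathcal R^y$. Its graded ring is
\[
A^y=\bigoplus A^y_{m,\lambda},\qquad A^y_{m,\lambda}=\FF^\lambda\mathcal R^y_m/\FF^{>\lambda}\mathcal R^y_m .
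\]

\begin{lemma}\label{crude}
Functions vanishing on $F_y$ have order at least $1$. Every nonzero germ has finite order. If $V$ is a holomorphic vector field near $F_y$, then $v(\LL_V\sigma)\ge v(\sigma)-C_m$ for all $\sigma\in\mathcal R_m^y$.
\end{lemma}

\begin{proof}
A function vanishing on $F_y$ descends to $Y$, so it is $O(\sqrt\tau)$ on $D^y_\tau$. This proves the first assertion.

By Theorem \ref{JS}, an $\omega_\tau$-ball of radius $\sqrt\tau$ contains the concentric $\omega(0)$-ball of radius $\tau^C$ when $\tau$ is small. The volume forms of the two metrics differ by a factor of at most $\tau^{-C}$. The proof of \eqref{sup} and Cauchy's estimates in fixed charts therefore bound the $k$th derivatives of $\sigma$ on $D^y_{\tau/a}$ by $\tau^{-C_{m,k}}\|\sigma\|_{\tau,0}$. Taking $k\le1$ gives the last assertion. If $v(\sigma)=\infty$, all derivatives of $\sigma$ vanish on $F_y$, so $\sigma=0$.
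\end{proof}

\begin{proposition}\label{graded}
Let $X$ be the limit along $(y_i,\tau_i)$, with anticanonical ring $H$.
\begin{enumerate}
\item $\dim A^y_{m,\lambda}=\dim H_{m,\lambda}$ for all $y\in Z$.
\item For each $(m,\lambda)$, let $P_{m,\lambda}(y)$ be a complement of $\FF^{>\lambda}\mathcal R^y_m$ in $\FF^\lambda\mathcal R^y_m$. Assume that it has a basis defined on a fixed neighborhood of $\pi^{-1}(Z)$ and depending continuously on $y$. Then, along a subsequence, there are linear isomorphisms $g_i:H_{m,\lambda}\to P_{m,\lambda}(y_i)\simeq A^{y_i}_{m,\lambda}$ such that $g_is\to s$ on all of $X^\circ$, with $c_i=0$. Moreover, with the product taken in $A^{y_i}$,
\begin{equation}\label{approx}
g_i^{-1}(g_is\cdot g_is')\longrightarrow ss'\qquad(s,s'\in H).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $y$, and let $\lambda$ lie outside the spectrum. Apply Lemma \ref{lift} to the sum of the eigenspaces with $\lambda'<\lambda$ on a tangent shrinker at $y$. At one sufficiently small scale, all nonzero lifts have twisted frequency less than $\lambda$. By Lemma \ref{three}, with $c$ kept fixed, this persists at all smaller scales. So the lifts have order less than $\lambda$, and
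\begin{equation}\label{lower}
\sum_{\lambda'<\lambda}\dim A^y_{m,\lambda'}\ge\sum_{\lambda'<\lambda}\dim H_{m,\lambda'} .
\end{equation}

Now let $\lambda$ lie in the spectrum, and take $c=0$. Let $P\subset\FF^\lambda\mathcal R^y_m$ be finite dimensional with $P\cap\FF^{>\lambda}=0$. We claim that $\phi_\sigma(\tau)\to\lambda$ uniformly on $\PP(P)$. Let $\epsilon>0$ be small. At small scales $\phi_\sigma(\tau)>\lambda-\epsilon$, since otherwise Lemma \ref{three} would give $v(\sigma)<\lambda$. By the same lemma, the open sets $\{\phi_\sigma(\tau)<\lambda+\epsilon\}$ eventually increase as $\tau$ decreases. They cover the compact space $\PP(P)$, which proves the claim.

Apply Lemma \ref{compact} at the scales $a^j\tau_i$ for all $j$. Bases of $P$ that are orthonormal at scale $\tau_i$ then subconverge on the whole smooth locus of a tangent shrinker at $y$, and all their norms converge. By the claim and \eqref{parseval}, the limits are orthonormal and homogeneous of degree $\lambda$. Thus $\dim A^y_{m,\lambda}\le\dim H_{m,\lambda}$. Together with \eqref{lower}, this proves part 1.

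In part 2, the same covering argument applies to the compact set of pairs $(y,[\sigma])$ with $\sigma\in P_{m,\lambda}(y)$, because the norms are continuous in $y$. So orthonormal bases of $P_{m,\lambda}(y_i)$ subconverge to an orthonormal basis of $H_{m,\lambda}$. This defines $g_i$ along a diagonal subsequence.

Let $s,s'$ be homogeneous with $ss'\in H_{m,\lambda}$. Write the product of germs as
\[
g_is\cdot g_is'=p_i+e_i,\qquad p_i\in P_{m,\lambda}(y_i),\quad e_i\in\FF^{>\lambda}.
\]
By \eqref{sup}, the left side has bounded norm at each scale $a^j\tau_i$, and it converges to $ss'$. Divide by $b_i=1+\|p_i\|_{\tau_i,0}$. Along a subsequence, $p_i/b_i$ converges to an element of $H_{m,\lambda}$. Hence $e_i/b_i$ converges, together with its norms, to some $e\in H_{m,\lambda}$.

If $e_i\ne0$, Lemma \ref{three} gives $\phi_{e_i}(\tau_i)>\lambda+\epsilon$ for large $i$ and a fixed $\epsilon>0$. Therefore $e=0$. It follows that $b_i$ is bounded and $p_i\to ss'$, which is \eqref{approx}.
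\end{proof}

\section{Algebraic part}

\subsection{Equivariant degeneration}

Let $H$ be the anticanonical ring of a limit shrinker $X$. We say that a bigraded algebra $A$ \emph{approximates} $H$ if there are bigraded linear isomorphisms $g_i:H\to A$ satisfying \eqref{approx}. By Proposition \ref{graded} with $Z=\{y\}$, the algebra $A^y$ approximates the ring of every tangent shrinker at $y$.

Choose a finite sum $Q$ of spaces $H_{m,\lambda}$ with $(m,\lambda)\ne(0,0)$ that generates $H$. Put
\[
S=\operatorname{Sym}Q,\qquad I_\infty=\ker(S\to H),
\]
and let $G$ be the group of bigraded linear automorphisms of $Q$. The stabilizer of $I_\infty$ in $G$ is $\Aut(H)$. By \cite{HS}, the bigraded ideals with the same Hilbert function as $I_\infty$ form a projective scheme $\operatorname{Hilb}$, which embeds $G$-equivariantly in a finite product of Grassmannians.

\begin{lemma}\label{hilb}
Suppose that $A$ approximates $H$.
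\begin{enumerate}
\item The homomorphisms $S\to A$ induced by $g_i|_Q$ are surjective. Their kernels $I_i$ lie in one $G$-orbit and converge to $I_\infty$ in $\operatorname{Hilb}$.
\item There is an ideal $I'$ in this orbit with the following property. Every torus in $G$ fixing $I'$ lies in $\Aut(H)$ and commutes with a one-parameter subgroup $\zeta$ of $\Aut(H)$ such that $\lim_{t\to0}\zeta(t)I'=I_\infty$.
\item A nonzero derivation of $A$ of bidegree $(0,\delta)$ with $\delta<0$ has $\delta=-1$ and is nonzero on $A_{0,1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each bidegree, the composition of $S\to A$ with $g_i^{-1}$ converges to the surjection $S\to H$. So it is surjective for large $i$, and the kernels converge. The subspace $g_i(Q)\subset A$ does not depend on $i$. This proves part 1. Part 2 follows from Lemma \ref{slice} and Proposition \ref{matsushima}.

For part 3, let $\mathcal D$ be the derivation. Rescale $g_i^{-1}\mathcal Dg_i$ so that its restriction to $Q$ has norm one. Along a subsequence these restrictions converge. By the Leibniz rule and \eqref{approx}, the rescaled maps then converge in every bidegree to a nonzero derivation of $H$ of bidegree $(0,\delta)$. By Section \ref{pff} and Proposition \ref{matsushima}, $\delta=-1$ and the limit is nonzero on $H_{0,1}$. Hence $\mathcal D$ is nonzero on $A_{0,1}$.
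\end{proof}

\begin{proposition}\label{invariant}
Let $V$ be a holomorphic vector field near $F_y$ such that $Vh$ vanishes on $F_y$ for every $h\in\mathcal R^y_0$. Then $\LL_V\FF^\lambda\subset\FF^\lambda$ for all $\lambda$.
\end{proposition}

\begin{proof}
By Lemma \ref{hilb}, there are finitely many germs $\sigma_j$ whose classes generate $A^y$. Let $\delta$ be the minimum of $0$ and the numbers $v(\LL_V\sigma_j)-v(\sigma_j)$.

Let $\sigma\in\FF^\lambda\mathcal R^y_m$, and let $L$ be large. Since the spectrum is discrete, $\sigma$ is congruent modulo $\FF^L$ to a linear combination of monomials in the $\sigma_j$, in each of which the orders of the factors add up to at least $\lambda$. The Leibniz rule and Lemma \ref{crude} give $v(\LL_V\sigma)\ge\min(\lambda+\delta,L-C_m)$. Hence $\LL_V\FF^\lambda\subset\FF^{\lambda+\delta}$.

If $\delta<0$, then $\LL_V$ induces a nonzero derivation of $A^y$ of bidegree $(0,\delta)$. By Lemma \ref{hilb}, some function $h$ has $v(Vh)=0$. But $v(Vh)\ge1$ by Lemma \ref{crude}. So $\delta=0$.
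\end{proof}

\subsection{Rigidity of the model}

\begin{proposition}\label{rigid}
Suppose that $H^N$ has a separated, multiplicative, $\TT_N$-invariant filtration $\FF$ whose graded ring $A$ approximates $H$. Then $H\simeq H^N$ as bigraded algebras, and $X$ is smooth and holomorphically isometric to $N$. Moreover,
\[
\FF^\lambda H^N_m=\bigoplus_{\lambda'\ge\lambda}H^N_{m,\lambda'}.
\]
\end{proposition}

\begin{proof}
The torus $\TT_N$ acts on $A$. Write $A=S/I'$ as in Lemma \ref{hilb}. Then $\TT_N$ acts on $Q$ as a subgroup of $\Aut(H)$, and commutes with a one-parameter subgroup $\zeta$ that degenerates $I'$ to $I_\infty$. Let $\TT'\subset\Aut(H)$ be a maximal torus containing both. It also contains the central torus that defines the bigrading. Let $\TT$ be its image in $\Aut(X)$, that is, its quotient by the $\CC^*$ defining the degree $m$. We regard $\xi$, $\xi_N$ and $\zeta$ as elements of $\mathfrak t$.

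Choose a basis of $Q$ consisting of $\TT'$-eigenvectors, and lift its image in $A$ to $\TT_N$-eigenvectors in $H^N$. This defines a homomorphism $S\to H^N$, with kernel $I$. It preserves $m$ and the $\TT_N$-weight. The variables with $m=0$ lift to nonconstant functions, so they have positive $\xi_N$-weight. Hence the pieces of $S$ with fixed $m$ and fixed $\TT_N$-weight are finite dimensional, as are those of $H^N$. Since $\FF$ is separated, subtracting leading terms inside such a piece shows that $S\to H^N$ is surjective. Thus $I$, $I'$ and $I_\infty$ have the same dimension in every piece.

For $\eta\in\mathfrak t$, let $\ini_\eta I$ be the ideal of terms of lowest $\eta$-weight. Since $I$ is homogeneous in $m$, this does not depend on the lift of $\eta$ to $\mathfrak t'$. By construction $\ini_\xi I\subset I'$, and equality follows by counting dimensions. Also $\ini_\zeta I'=I_\infty$.

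Take finitely many $\TT'$-homogeneous generators of $I_\infty$. Each has the form $\ini_\zeta\ini_\xi p$ with $p\in I$. It therefore equals $\ini_\eta p$ when $\epsilon>0$ is small and $\eta$ is close enough to $\xi+\epsilon\zeta$. Counting dimensions again gives $\ini_\eta I=I_\infty$ for these $\eta$. Let $\mathcal U$ be the interior of the cone
\[
\{\eta\in\mathfrak t:\ini_\eta I=I_\infty\}.
\]
We have shown that $\xi\in\overline{\mathcal U}$. Since $I$ is $\TT_N$-invariant, $\mathcal U+\mathbb R\xi_N=\mathcal U$. Hence $\xi-\xi_N\in\overline{\mathcal U}$.

An integral $\eta\in\mathcal U$ defines a flat $\TT_N$-equivariant degeneration $\mathcal X\to\mathcal W\to\CC$ of $N\to W_N$, with central fiber $X\to W$. The total space $\mathcal X$ is normal, since its fibers are. For sufficiently divisible $l$, the relatively ample line bundle $\OO_{\mathcal X}(l)$ agrees with $-lK_{\mathcal X}$ away from $X$. As $X$ is a principal prime divisor, they agree everywhere. The rings $H_0$ and $H^N_0$ have the same $\TT_N$-character, so $\xi_N$ lies in the Reeb cone of $X$. This is therefore a special test configuration, and Theorem \ref{EZ} gives
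\[
D\WW(\xi_N)[\eta]\ge0 .
\]

We conclude by convexity, as in \cite{LX}. By density of rational vectors, the inequality also holds for $\eta=\xi-\xi_N$. So $\WW(\xi)\ge\WW(\xi_N)$, and Proposition \ref{volume} forces $\xi_N=\xi$ in $\mathfrak t$. Then $D\WW(\xi_N)=0$, so our test configurations have zero Futaki invariant. By Theorem \ref{EZ} they are products. Thus $(X,\xi)\simeq(N,\xi_N)$ and $H\simeq H^N$. In particular $X=X^\circ$, so $\omega$ is a smooth complete shrinker metric. The uniqueness in Theorem \ref{EZ} identifies it with $\omega_N$.

Since $\xi=\xi_N$ in $\mathfrak t$, the grading of $A$ by $\FF$ and the grading inherited from $H^N$ differ by a constant multiple of $m$. They have the same Hilbert function, so the multiple is zero. This proves the last assertion.
\end{proof}

\section{The Proof of Main Theorems}

Suppose that $\pi$ is modeled at $y_0$ on $N=\CC^d\times N'$. For now $N'$ is any shrinker, and $d=0$ is allowed. The map $\iota$ identifies the germs $(W_N,o)$ and $(Y,y_0)$. Let $o'$ be the vertex for $N'$, and let $Z\subset Y'$ correspond to a small closed ball about the origin in $\CC^d\times\{o'\}$. Composing $\iota$ with translations gives maps $\iota_y$ which show that $\pi$ is modeled on $N$ at every $y\in Z$.

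\begin{proposition}\label{uniform}
For any $y_i\in Z$ and $\tau_i\to0$, there are biholomorphisms $\Gamma_i$ of $N$ such that
\[
\tau_i^{-1}(\iota_{y_i}\circ\Gamma_i)^*\omega(T+\tau_is)\longrightarrow\omega_N(s)\quad\text{in }C^\infty_{\rm loc}(N\times(-\infty,0)).
\]
The preimages of the fibers $F_{y_i}$ stay in a compact set.
\end{proposition}

\begin{proof}
First fix $y\in Z$ and work with the admissible set $\{y\}$. Use $\iota_y$ to regard $H^N$ as a subring of $\mathcal R^y$. Since $q_N$ is projective, $\mathcal R^y_m=H^N_m+\mathfrak m_y^k\mathcal R^y_m$ for every $k$, where $\mathfrak m_y$ is the maximal ideal of $y$. By Lemma \ref{crude}, the filtration induced on $H^N$ is separated and has graded ring $A^y$.

The torus $\TT_N$ fixes the vertex, so this filtration is $\TT_N$-invariant by Proposition \ref{invariant}. Proposition \ref{rigid} now shows that every tangent shrinker at $y$ is $N$. It also shows that
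\[
P_{m,\lambda}(y)=(\iota_y)_*H^N_{m,\lambda}
\]
is a complement of $\FF^{>\lambda}\mathcal R^y_m$ in $\FF^\lambda\mathcal R^y_m$.

Hence the entropy and the spectrum are constant on $Z$, and Section 3 applies to all of $Z$. The spaces $P_{m,\lambda}(y)$ depend continuously on $y$ and identify every algebra $A^y$ with $H^N$.

It suffices to prove the convergence along a subsequence of any given subsequence. After composing with the soliton flow of $N$, we may also assume that each $\tau_i$ is a power of $a$. Let $X$ be a limit along $(y_i,\tau_i)$. By Proposition \ref{graded}, $H^N$ approximates $H$. Proposition \ref{rigid}, applied to the weight filtration, shows that $H\simeq H^N$ and that $X$ is holomorphically isometric to $N$.

So the ideals $I_i$ of Lemma \ref{hilb} converge to $I_\infty$ inside the orbit $G\cdot I_\infty$. Orbits are locally closed, so $I_i=h_iI_\infty$ with $h_i\to1$ in $G$. The maps $g_i\circ h_i$ on $Q$ then extend to algebra isomorphisms $j_i:H\to H^N$, and $(\iota_{y_i})_*j_is\to s$ on $X$ for all $s\in H$. Let $\Gamma_i:X\to N$ be the corresponding biholomorphisms.

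Embed $X$ in the product of an affine space and a projective space, using finitely many elements of $H_0$ and of some $H_m$. The convergence of these sections says that
\[
\Gamma_i^{-1}\circ\iota_{y_i}^{-1}\circ\psi_i\longrightarrow\operatorname{id}_X\quad\text{in }C^\infty_{\rm loc}(X).
\]
We may therefore replace $\psi_i$ by $\iota_{y_i}\circ\Gamma_i$ in Theorem \ref{limit}. Identifying $X$ with $N$ by a holomorphic isometry gives the convergence. After a translation in the flat factor of $N$, this isometry also matches the soliton potentials. The last assertion then follows from \eqref{gauss}, the diameter bound and the completeness of $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Part 1 is Proposition \ref{uniform} with $d=0$.

For part 2, put $E=\pi^{-1}(Z)$ and $\rho(x,\tau)=d_\tau(x,E)/\sqrt\tau$. Proposition \ref{uniform} gives, for every $L$,
\begin{equation}\label{near}
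\sup\{\tau|\Rm|(x,T-\tau):\rho(x,\tau)\le L\}<\infty .
\end{equation}
If $N'$ is compact, then $E$ is a neighborhood of $F_{y_0}$ and we are done.

Let $N'$ be asymptotically conical. By \cite[Theorem A]{CDS}, its fibration is an isomorphism away from the central fiber $E'$. This fiber has positive dimension. Otherwise $N'$ would be a smooth affine cone, hence an affine space, and so flat by Theorem \ref{EZ}. Thus $\CC^d\times E'$ is the union of the compact curves in $N$, and every biholomorphism of $N$ preserves it.

Choose a small neighborhood $Y''$ of $y_0$ whose closure meets $\CC^d\times\{o'\}$ only in the relative interior of $Z$. Let $L\ge1$, and suppose that $\pi(x_i)\in Y''$, $\tau_i\to0$ and $\rho(x_i,\tau_i)=L$. Let $y_i\in Z$ lie under a point of $E$ nearest to $x_i$, and apply Proposition \ref{uniform}. The preimages of the $x_i$ subconverge to a point $x_\infty\in N$.

By the choice of $Y''$ and the bound $\pi^*\omega_Y\le C\omega_\tau$, each compact subset of $\CC^d\times E'$ is mapped into $E$ for large $i$. So $x_\infty$ has distance at least $L$ from $\CC^d\times E'$. Quadratic decay gives $|\Rm|\le CL^{-2}$ on $B(x_\infty,L/2)$, with $C$ independent of $L$.

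Consequently there is $\tau_L>0$ with the following property. If $\pi(x)\in Y''$, $\tau\le\tau_L$ and $\rho(x,\tau)=L$, then $|\Rm|\le2CL^{-2}\tau^{-1}$ on the $\omega_\tau$-ball of radius $L\sqrt\tau/4$ about $x$. Perelman's noncollapsing and pseudolocality theorems \cite[Theorems 4.1 and 10.3]{Per} give $\epsilon\in(0,1)$, independent of $L$, such that $|\Rm|\le(\epsilon L)^{-2}\tau^{-1}$ at $x$ for a further time $(\epsilon L)^2\tau$, as long as the flow exists. Fix $L=1/\epsilon$. For such $x$ and $\tau$ we obtain
\begin{equation}\label{far}
|\Rm|(x,T-\tau')\le1/\tau\le1/\tau'\qquad\text{for all }0<\tau'\le\tau .
\end{equation}

Now let $x$ lie in the neighborhood $\pi^{-1}(Y'')\cap\{\rho(\cdot,\tau_L)<L\}$ of $F_{y_0}$, and let $\tau'\le\tau_L$. If $\rho(x,\tau')\le L$, we use \eqref{near}. Otherwise $\rho(x,\tau)=L$ for some $\tau\in(\tau',\tau_L)$ by continuity, and we use \eqref{far}. This proves \eqref{typeI} near $F_{y_0}$.
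\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
At a point of $B$, coordinates adapted to $B$ show that $\pi$ is modeled on $\CC^d\times\Tot\OO_{\PP^{n-d-1}}(-1)$. The second factor carries the FIK shrinker, which is asymptotically conical \cite{FIK}. At every other point of $Y$, $\pi$ is modeled on the Gaussian shrinker $\CC^n$. Part 2 of Theorem \ref{general} and the compactness of $M$ give \eqref{typeI} on all of $M$. Part 1 identifies the pointed limits.
\end{proof}

\end{document}
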